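\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\numberwithin{prop}{section}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{ex}[prop]{Example}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\brs}[1]{\left| #1 \right|}
\newcommand{\IP}[1]{\left<#1\right>}
\newcommand{\N}{\nabla}
\newcommand{\Ob}{\nabla^{\mathrm{Ob}}}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\kk}{\mathfrak k}
\newcommand{\pp}{\mathfrak p}
\renewcommand{\i}{\sqrt{-1}}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Spin}{Spin}

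\begin{document}

\title{Strong HKT manifolds, canonical symmetries, and $Q$-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A compact string background carries a canonical Bismut parallel vector field. We show that on a strong HKT manifold of any dimension this field generates a direct sum of copies of $\mathfrak u(2)$. This removes the integrability hypothesis from the reduction theorem of Kennon and Streets, and proves the conjecture that under that hypothesis the algebra is $\mathfrak u(2)$. In dimension eight we identify the reduced system with a linear equation for the $Q$-curvature of an anti-self-dual conformal structure, and we solve it under necessary and sufficient conditions. We obtain compact, simply connected, irreducible strong HKT manifolds with nonflat Bismut connection in every dimension $4n \geq 8$, and infinitely many such strong torsion $G_2$ and $\Spin(7)$ manifolds.
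\end{abstract}

\maketitle

\section{Introduction}

A string background is a Riemannian manifold with a closed three-form $H$ for which the Bismut connection $\N = D + \tfrac12 g^{-1}H$ has reduced holonomy. A compact string background is a generalized Ricci soliton in two ways, with respect to its Lee form $\theta$ and with respect to a potential $f$. Comparing the two equations gives
\begin{align*}
V = \theta^{\sharp} - \N f, \qquad \N V = 0.
\end{align*}
Kennon and Streets \cite{KS} showed in a number of settings that the geometry transverse to this canonical symmetry is a string generalized Ricci soliton.

For strong hyperK\"ahler with torsion (HKT) manifolds their theorem is conditional. It assumes that $V, IV, JV, KV$ span an integrable distribution, and concludes that these fields span $\mathfrak t^4$ or $\mathfrak u(2)$ (\cite{KS} Theorem 4.3). Brienza, Fino, Grantcharov and Verbitsky \cite{BFGV} obtained $\mathfrak u(2)$ for simply connected manifolds of dimension eight, and the conjecture that $\mathfrak t^4$ never occurs is recorded in \cite{KS} Remark 4.4. In dimension eight, when the algebra integrates to a free action, Papadopoulos \cite{Pap} showed that the quotient is anti-self-dual with positive scalar curvature.

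The existence theory is less developed. Nonflat compact Bismut-Hermitian-Einstein threefolds were found recently \cite{ALL}. However, the compact strong HKT manifolds listed as known in \cite{BS} are all local products of hyperK\"ahler manifolds and Lie groups (see \cite{Wit} \S 8 for a proposed source of others). In $G_2$ geometry, the first complete strong torsion structures that are not local Riemannian products appeared in \cite{FF}, and they are noncompact.

In this paper we carry out the HKT reduction with no extra hypothesis, and we solve the reduced equations in dimension eight. The results are as follows.
\begin{enumerate}
\item In every dimension, the smallest quaternionic Lie algebra of vector fields containing $V$ is $\mathfrak u(2)^{\oplus k}$ (Theorem \ref{t:structure}). The hypothesis of \cite{KS} holds exactly when $k = 1$, which proves the conjecture. Every $k$ occurs (Example \ref{ex:k}).
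\item The geometry transverse to this algebra is always a conformally balanced string generalized Ricci soliton (Theorem \ref{t:reduction}).
\item In dimension eight, apart from local products, the transverse geometry consists of an anti-self-dual metric with scalar curvature $s > 0$ and a closed anti-self-dual form $\alpha$. The whole system is the single equation
\begin{align} \label{f:main}
Q = \brs{\alpha}^2,
\end{align}
where $Q$ is Branson's $Q$-curvature (Theorem \ref{t:eight}).
\item Such a solution exists in a given conformal class if and only if the class contains a metric with $s>0$ and $\int Q = \int \brs{\alpha}^2$. It is unique up to scale. This gives an existence and uniqueness theorem of Calabi-Yau type for strong HKT metrics on hypercomplex eight-manifolds with $b_1 = 0$ (Theorem \ref{t:CY}).
\item There are compact, simply connected, irreducible, nonflat strong HKT manifolds of every dimension $4n \geq 8$ with any prescribed $b_2$. Those of dimension eight are also strong torsion $\Spin(7)$ manifolds. There are compact, simply connected, irreducible strong torsion $G_2$ manifolds with $b_2 = 4p$ for every $p \geq 1$ (Theorem \ref{t:examples} and Example \ref{ex:explicit}).
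\end{enumerate}

The first two results come from the derivative of $V$ with respect to the Obata connection, which turns out to be Bismut parallel. On $SU(3)$ the corresponding vector field was used by Soldatenkov \cite{Sol}. The hypercomplex manifolds in the remaining results are the twisted Swann bundles of Joyce \cite{Joy} and Pedersen, Poon and Swann \cite{PPS}, and the bases of our examples are orbifolds due to LeBrun \cite{LeB} and Atiyah and LeBrun \cite{AL}.

\begin{rmk}
We do not classify strong HKT manifolds above dimension eight, nor the anti-self-dual structures that satisfy the two conditions in (4). The Bismut holonomy of our examples lies in $Sp(1)$. Whether $Sp(n-1)$ occurs for $n \geq 3$, and whether $G_2$ occurs with $H \neq 0$, are left open. Our examples conflict with two rigidity statements in \cite{BFGV, Pap}, which we do not use. See Remark \ref{r:conflict}.
\end{rmk}

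\section{The canonical symmetry algebra} \label{s:algebra}

All manifolds are connected. We write $(I_0, I_1, I_2, I_3) = (\Id, I, J, K)$ and $\omega_a = g(I_a \cdot, \cdot)$. Unless stated otherwise, $(a,b,c)$ is a cyclic permutation of $(1,2,3)$. Complex structures act on one-forms by metric duality, and on higher forms multiplicatively.

\subsection{Definitions and structure theorems}

\begin{defn}
A hyperHermitian manifold $(M^{4n}, g, I, J, K)$ is \emph{HKT} if $H = -I_a d\omega_a$ is independent of $a$. In that case $\N = D + \tfrac12 g^{-1}H$ preserves $g, I, J, K$, and the \emph{Lee form}
\begin{align*}
\theta(X) = -\tfrac12 \sum_i H(I_a X, e_i, I_a e_i)
\end{align*}
is independent of $a$. The structure is \emph{strong} if $dH = 0$. The \emph{Obata connection} $\Ob$ is the unique torsion-free connection preserving $I, J, K$.
\end{defn}

\begin{thm} \label{t:known} (\cite{KS} Theorem 4.2, \cite{GJS} Proposition 2.6) On a compact strong HKT manifold there is a function $f$, unique up to a constant, with $\Rc^{\N} + \N df = 0$. The vector field $V = \theta^{\sharp} - \N f$ is $\N$-parallel, and it vanishes if and only if $g$ is hyperK\"ahler.
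\end{thm}

For the rest of this section $M$ is compact and strong HKT, and `parallel' refers to $\N$. Let $\pp$ be the space of parallel vector fields, and define $B_X$ by $g(B_X Y, Z) = H(X,Y,Z)$. Each $X \in \pp$ is Killing and satisfies
\begin{align} \label{f:Lie}
dX^{\flat} = i_X H, \qquad L_X H = 0, \qquad L_X = \N_X - B_X,
\end{align}
where $B_X$ acts on tensors as a derivation. In particular $X$ preserves $\N$, so $L_X$ maps parallel tensors to parallel tensors. Thus $\pp$ is a Lie algebra, closed under $I,J,K$. Its inner product is $\mathrm{ad}$-invariant, because $g([X,Y],Z) = -H(X,Y,Z)$.

The flow of $X \in \pp$ preserves $df$ by uniqueness. So $Xf$ is constant, and it is zero because $f$ has a critical point. Hence $\theta = V^{\flat}$ on $\pp$, which reads
\begin{align} \label{f:trace}
\tr (I_a B_X) = 2 g(I_a V, X), \qquad X \in \pp.
\end{align}

\begin{lemma} \label{l:positive} For $X \in \pp$ one has $\brs{L_X I_a}^2 = 4 g([I_a V, X], I_a X)$.
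\begin{proof}
Take $a = 1$. The function $\tr(I B_{IX})$ is constant by (\ref{f:trace}). Differentiating it along $X$, which preserves $g$ and $H$, gives
\begin{align*}
0 = \tr\left((L_X I) B_{IX}\right) + \tr\left(I B_{[X,IX]}\right).
\end{align*}
The second term is $2g(IV, [X,IX]) = 2g([IV,X],IX)$. Since $L_X I$ anticommutes with $I$, the first term involves only the $I$-antilinear part of $B_{IX}$. By (\ref{f:Lie}) and the integrability condition $L_{IX}I = I L_X I$, this part is
\begin{align*}
\tfrac12 I [B_{IX}, I] = -\tfrac12 I L_{IX} I = \tfrac12 L_X I.
\end{align*}
As $L_X I$ is skew, the first term equals $-\tfrac12 \brs{L_X I}^2$.
\end{proof}
\end{lemma}

We call $X$ \emph{triholomorphic} if it preserves $I, J, K$. By Lemma \ref{l:positive} and $\mathrm{ad}$-invariance, $V$ is triholomorphic.

\begin{lemma} \label{l:Obata} Let $X, Y \in \pp$ be triholomorphic, and set $A_X = -\Ob X$. Then
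\begin{enumerate}
\item $A_X$ is parallel and symmetric, and commutes with $I,J,K$,
\item $L_{I_a X} I_b = [I_a, I_b] A_X$ and $[I_a X, I_b Y] = I_a I_b A_X Y - I_b I_a A_Y X$ for all $0 \leq a, b \leq 3$,
\item $\tr A_X = 2 g(V,X)$.
\end{enumerate}
\begin{proof}
As $\Ob$ is torsion-free, $L_Z I_b = -[\Ob Z, I_b]$ for every vector field $Z$. Taking $Z = X$ shows that $A_X$ commutes with $I_b$. Item (2) then follows from $\Ob(I_a X) = -I_a A_X$. In particular $2KA_X = L_{IX} J$. This tensor is parallel and skew because $IX \in \pp$, which gives (1). Finally we multiply $2KA_X = -[B_{IX}, J]$ by $K$ and take the trace to get $\tr A_X = \tr(I B_{IX})$. Now (3) follows from (\ref{f:trace}).
\end{proof}
\end{lemma}

\begin{thm} \label{t:structure} Let $M$ be a compact strong HKT manifold which is not hyperK\"ahler, and let $A = -\Ob V$. Then
\begin{enumerate}
\item $A$ is parallel, symmetric, nonnegative and quaternion-linear.
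\item Let $\lambda_1, \dots, \lambda_k$ be the distinct positive eigenvalues of $A$, with eigenbundles $T_j$ and orthogonal projections $\pi_j$. Then $V = \sum V_j$, where $V_j = \pi_j V$ is parallel and triholomorphic, and
\begin{align*}
\Ob V_j = -\lambda_j \pi_j, \qquad 2\brs{V_j}^2 = \lambda_j \rk T_j.
\end{align*}
\item The fields $V_j, IV_j, JV_j, KV_j$ span a Lie algebra $\kk \cong \mathfrak u(2)^{\oplus k}$. It is the smallest Lie algebra of vector fields which contains $V$ and is closed under $I,J,K$. It preserves each eigenbundle of $A$, and the span of $I,J,K$ on each eigenbundle.
\item $\{V, IV, JV, KV\}$ span an integrable distribution if and only if $k = 1$. In that case they span $\mathfrak u(2)$.
\end{enumerate}
\begin{proof}
By Lemma \ref{l:Obata}, $A$ is parallel, symmetric and quaternion-linear. Set $X_m = A^m V \in \pp$. We claim that $X_m$ is triholomorphic and that $A_{X_m} = A^{m+1}$.

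By Lemma \ref{l:Obata}(2) we have $[I_aV, I_bV] = 2 I_c X_1$, so the Jacobi identity gives $\sum_{a=1}^3 [I_a V, I_a X_1] = 0$. Pairing this with $X_1$ and using Lemma \ref{l:positive}, we get $\sum_a \brs{L_{X_1} I_a}^2 = 0$. So $X_1$ is triholomorphic.

Next we take the Lie derivative of $I$ along both sides of $2KX_1 = [IV, JV]$. Since $L_{IV} I = 0$, this gives
\begin{align*}
4 J A_{X_1} = L_{IV} L_{JV} I = L_{IV}(-2KA) = 4JA^2 - 2K L_{IV} A.
\end{align*}
Thus $L_{IV} A = 2I(A^2 - A_{X_1})$. The left side is symmetric because $IV$ is Killing, and the right side is skew. Hence $L_{IV} A = 0$, and in the same way $L_{JV} A = L_{KV} A = 0$.

Since $[I_a V, V] = 0$, it follows that $[I_a V, X_m] = 0$ for all $m$. So $X_m$ is triholomorphic by Lemma \ref{l:positive}. If $A_{X_m} = A^{m+1}$, then Lemma \ref{l:Obata}(2) gives
\begin{align} \label{f:generate}
[I_aV, I_bX_m] = 2I_c X_{m+1}.
\end{align}
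Differentiating $I$ as before, we get $4JA_{X_{m+1}} = L_{IV}(-2KA^{m+1}) = 4JA^{m+2}$. The claim follows by induction.

The eigenvalues of $A$ are constant, so the projection $\pi$ onto the eigenbundle of an eigenvalue $\lambda$ is a polynomial in $A$. By the claim, $\pi V$ is triholomorphic and $A_{\pi V} = \lambda \pi$. Lemma \ref{l:Obata}(3) now gives $2 \brs{\pi V}^2 = \lambda \rk \pi$. Therefore $\lambda \geq 0$, and $\pi V \neq 0$ exactly when $\lambda > 0$. This proves (1) and (2).

By Lemma \ref{l:Obata}(2), for all $0 \leq a,b \leq 3$ we have
\begin{align} \label{f:brackets}
[I_a V_i, I_b V_j] = \delta_{ij} \lambda_j [I_a, I_b] V_j, \qquad L_{I_a V_j} I_b = \lambda_j [I_a, I_b] \pi_j.
\end{align}
So $\kk \cong \mathfrak u(2)^{\oplus k}$, and minimality follows from (\ref{f:generate}). The fields $V_j$ preserve $A$, since they preserve $\Ob$ and $V$. By (\ref{f:generate}), the fields $I_aV_j$ lie in the Lie algebra generated by $IV, JV, KV$, so they preserve $A$ too. With (\ref{f:brackets}) this proves (3). Finally, the brackets $[I_aV, I_bV] = 2 \sum_j \lambda_j I_c V_j$ lie in the quaternionic span of $V$ if and only if $k = 1$.
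\end{proof}
\end{thm}

\begin{ex} \label{ex:k}
On a quaternionic Hopf surface $A$ is a positive multiple of the identity. By Theorem \ref{t:eight} below, the same is true on $SU(3)$. Scaling $g$ by a constant divides $A$ by that constant. So a product of $k$ Hopf surfaces, or of $k$ copies of $SU(3)$, has $\kk = \mathfrak u(2)^{\oplus k}$ for generic scales of the factors. The integrability assumed in \cite{KS} can therefore fail, even when $M$ is simply connected.
\end{ex}

\subsection{Dimension reduction}

The algebra $\kk$ spans a parallel distribution $\VV$, and we set $\HH = \VV^{\perp}$. The orthogonal projection $\mu : TM \to \kk$ is a principal connection. Let $F$ be its curvature, and let $\hat g$ and $\hat H$ be the horizontal parts of $g$ and $H$.

\begin{thm} \label{t:reduction} Let $M$ be a compact strong HKT manifold which is not hyperK\"ahler. Then
\begin{enumerate}
\item $\hat g$, $\hat H$ and $f$ are basic, and $H = CS(\mu) + \hat H$.
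\item The Bismut connection $\hat \N$ of $(\hat g, \hat H)$ preserves the horizontal part of each eigenbundle of $A$, together with its quaternionic structure.
\item $(\hat g, F, \hat H, f)$ is a gradient string generalized Ricci soliton. That is,
\begin{align*}
d \hat H + \IP{F \wedge F} = 0, \qquad \Rc^{\hat \N} + F^2 + \hat \N df = 0, \qquad \sum_i (\hat \N_{e_i} F)(e_i, \cdot) = i_{\N f} F,
\end{align*}
where $F^2(Y,Z) = \sum_i \IP{F(e_i,Y), F(Z,e_i)}$.
\item The Lee form of the transverse structure is $df$.
\end{enumerate}
\begin{proof}
Given Theorem \ref{t:structure}, the computation is that of \cite{KS} \S 2 and \cite{GGS} \S 5. Let $\xi_{\gamma}$ be an orthonormal basis of $\kk$. By (\ref{f:Lie}) we have $F^{\gamma} = (i_{\xi_{\gamma}} H)|_{\HH}$. Also $H(\VV, \VV, \HH) = 0$, because $\kk$ is a subalgebra. Thus
\begin{align*}
H = H|_{\VV} + \sum \mu^{\gamma} \wedge F^{\gamma} + \hat H.
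\end{align*}
The first two terms make up $CS(\mu)$, whose differential is $\IP{F \wedge F}$. This gives (1) and the first equation of (3). Item (4) follows from $H(\VV,\VV,\HH) = 0$ and $\theta|_{\HH} = df$.

For basic horizontal fields $X, Y, Z$ we have $\N_X Y = \hat \N_X Y$, which gives (2). We also have $\N_{\xi_{\gamma}} Z = F^{\gamma}(Z, \cdot)^{\sharp}$ and $\mu([X,Y]) = -F(X,Y)$. Hence
\begin{align*}
R^{\N}(X,Y)Z &= R^{\hat \N}(X,Y)Z + \sum F^{\gamma}(X,Y) F^{\gamma}(Z,\cdot)^{\sharp},\\
R^{\N}(X, \xi_{\gamma})Z &= (\hat \N_X F)^{\gamma}(Z, \cdot)^{\sharp}.
\end{align*}
The remaining two equations of (3) are $\Rc^{\N} + \N df = 0$ evaluated on $(Y,Z)$ and on $(\xi_{\gamma}, Z)$.
\end{proof}
\end{thm}

\section{Strong HKT structures with anti-self-dual base} \label{s:ASD}

The leaves of $\VV$ need not be closed, so we describe the transverse geometry by forms on the total space.

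\subsection{Definitions and structure theorems}

\begin{defn} \label{d:frame}
Let $M$ be a compact manifold of dimension $7 + r$. An \emph{anti-self-dual frame of rank $r$} on $M$ consists of one-forms $\mu^1, \mu^2, \mu^3, \nu^1, \dots, \nu^r$ and two-forms $\sigma_1, \sigma_2, \sigma_3$ with the following properties.
\begin{enumerate}
\item The one-forms are pointwise independent. Their common kernel $\HH$ is complementary to the common kernel $\VV$ of the $\sigma_a$.
\item On $\HH$, the $\sigma_a$ are the fundamental forms of an almost hyperHermitian structure $(h, I_1, I_2, I_3)$. We orient $\HH$ so that they are self-dual.
\item There are a function $s$ and horizontal anti-self-dual two-forms $\eta_a, \alpha^i$ such that
\begin{gather} \label{f:frame}
\begin{split}
d\sigma_a &= \mu^c \wedge \sigma_b - \mu^b \wedge \sigma_c,\\
F^a := d\mu^a + \mu^b \wedge \mu^c &= -\tfrac{s}{12} \sigma_a + \eta_a, \qquad d\nu^i = \alpha^i.
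\end{split}
\end{gather}
\end{enumerate}
We write $\xi_a, \zeta_i$ for the basis of $\VV$ dual to $\mu^a, \nu^i$.
\end{defn}

By (\ref{f:frame}), the fields $\xi_a, \zeta_i$ span $\mathfrak{su}(2) \oplus \mathbb R^r$, with $[\xi_a, \xi_b] = \xi_c$. They preserve $h$, which therefore descends to the local leaf spaces. The triple $(\sigma_a)$ maps $M$ locally to the oriented frame bundle of $\Lambda^+$. The first equation in (\ref{f:frame}) determines $\mu$ uniquely, and it is satisfied by the Levi-Civita connection of $\Lambda^+$. By the decomposition of the curvature of $\Lambda^+$ \cite{AHS}, the second equation says that $W^+(h) = 0$ and that $s$ is the scalar curvature of $h$. Moreover $\sum \brs{\eta_a}^2 = \tfrac12 \brs{E}^2$, where $E$ is the trace-free Ricci tensor and forms are normed so that $\brs{\sigma_a}^2 = 2$. Conversely, the frame bundle of $\Lambda^+$ over a compact anti-self-dual orbifold carries a frame of rank zero whenever it is smooth.

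We set $\brs{\alpha}^2 = \sum \brs{\alpha^i}^2$. With $\Delta = \divg \N$, the $Q$-curvature of $h$ is
\begin{align} \label{f:Q}
Q = -\tfrac16 \Delta s + \tfrac{1}{24} s^2 - \tfrac12 \brs{E}^2.
\end{align}
A basic function $u$ defines a \emph{conformal change} of the frame,
\begin{align} \label{f:conformal}
\sigma_a \mapsto e^{2u} \sigma_a, \qquad \mu^a \mapsto \mu^a + I_a du, \qquad \nu^1 \mapsto \nu^1 + du,
\end{align}
where the other $\nu^i$ are unchanged. The first equation of (\ref{f:frame}) is preserved because $I_c du \wedge \sigma_b - I_b du \wedge \sigma_c = 2 du \wedge \sigma_a$. The other two are preserved by conformal invariance.

If $r = 4m+1$, we extend $I_a$ from $\HH$ to $TM$ by $I_a \zeta_1 = \xi_a$ and the quaternion relations, together with a constant orthogonal hypercomplex structure on the span of $\zeta_2, \dots, \zeta_r$. Then $I_a \nu^1 = \mu^a$, so these structures are unchanged by (\ref{f:conformal}).

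\begin{prop} \label{p:construction} Given an anti-self-dual frame of rank $r = 4m+1$, the $I_a$ are integrable. If $s > 0$, then
\begin{align} \label{f:metric}
g = \sum (\mu^a)^2 + \sum (\nu^i)^2 + \tfrac{s}{6} h
\end{align}
is HKT, the fields $\xi_a, \zeta_i$ are parallel, and
\begin{align*}
H &= \sum \mu^a \wedge F^a - \mu^{123} + \sum \nu^i \wedge \alpha^i - \tfrac16 \star_h ds,\\
dH &= \left( Q - \brs{\alpha}^2 \right) dV_h, \qquad \theta = 2 \nu^1 + d \log s.
\end{align*}
In particular $g$ is strong if and only if $Q = \brs{\alpha}^2$. In that case $f = \log s$ up to a constant.
\begin{proof}
By cyclic symmetry it suffices to treat $I = I_1$. Its canonical bundle is spanned by the product of $\nu^1 + \i \mu^1$, $\beta = \mu^2 + \i \mu^3$, $\sigma = \sigma_2 + \i \sigma_3$, and constant combinations of $\nu^2, \dots, \nu^r$. The first and last of these factors have differentials of type $(1,1)$, while
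\begin{align*}
d\beta = -\i \mu^1 \wedge \beta - \tfrac{s}{12} \sigma + \eta_2 + \i \eta_3, \qquad d\sigma = -\i \mu^1 \wedge \sigma + \i \beta \wedge \sigma_1.
\end{align*}
No term has antiholomorphic degree two, so $I$ is integrable.

Suppose first that $r = 1$, so that $\omega_1 = \nu \wedge \mu^1 + \mu^{23} + \tfrac{s}{6} \sigma_1$. For $b = 2,3$ we have $F^b + \tfrac{s}{6} \sigma_b = IF^b$. Hence
\begin{align*}
d\omega_1 = \mu^1 \wedge \alpha - \nu \wedge F^1 + \nu \wedge \mu^{23} + \mu^3 \wedge IF^2 - \mu^2 \wedge IF^3 + \tfrac16 ds \wedge \sigma_1.
\end{align*}
Applying $-I$ and using $I ds \wedge \sigma_1 = \star_h ds$ gives the stated $H$, which is cyclically symmetric. For $r > 1$, the remaining part of $\omega_a$ contributes $\sum_{i \geq 2} \nu^i \wedge \alpha^i$ for each $a$. So $g$ is HKT. The fields $\xi_a, \zeta_i$ are Killing, with $d\mu^a = i_{\xi_a} H$ and $d\nu^i = i_{\zeta_i} H$, so they are parallel. Next,
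\begin{align*}
dH &= \sum F^a \wedge F^a + \sum \alpha^i \wedge \alpha^i - \tfrac16 \Delta s \, dV_h = \left( \tfrac{1}{24} s^2 - \tfrac12 \brs{E}^2 - \brs{\alpha}^2 - \tfrac16 \Delta s \right) dV_h.
\end{align*}
Tracing $H$ gives $\theta$. Finally, if $dH = 0$ then $df - d\log s = 2\nu^1 - V^{\flat}$ is parallel and has a zero, so it vanishes.
\end{proof}
\end{prop}

\subsection{Dimension reduction}

\begin{thm} \label{t:eight} Let $M^8$ be a compact strong HKT manifold which is not hyperK\"ahler. Then exactly one of the following holds.
\begin{enumerate}
\item $A$ has two distinct eigenvalues. The universal cover of $M$ is the product of $\mathbb R \times S^3$ with either a second factor $\mathbb R \times S^3$ or a hyperK\"ahler four-manifold, and $b_1(M) > 0$.
\item After scaling, $A = \Id$. The structure is given by Proposition \ref{p:construction}, for a frame of rank one with $s > 0$, $Q = \brs{\alpha}^2$ and $\zeta_1 = \tfrac12 V$.
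\end{enumerate}
\begin{proof}
If $k = 2$ then $\kk$ spans $TM$. The universal cover is then the Lie group $(\mathbb R \times S^3)^2$, with a product bi-invariant metric and a product left-invariant hypercomplex structure.

Let $k = 1$, so that $\HH$ has rank four. In this rank a three-form is minus the Hodge dual of its Lee form, so $\hat H = -\star_{\hat g} df$ by Theorem \ref{t:reduction}(4). Set $\zeta = V / (2\lambda_1)$ and $\xi_a = I_a \zeta$. By (\ref{f:Lie}) and (\ref{f:brackets}), the skew endomorphisms $B_{\zeta}$ and $B_{\xi_a} + \tfrac12 I_a \pi_1$ commute with $I,J,K$. So they define anti-self-dual forms on $\HH$.

If $\ker A \neq 0$, then $\ker A = \HH$ and $F$ is anti-self-dual. The first equation of Theorem \ref{t:reduction}(3) becomes $\Delta_g f = -\brs{F}^2$, so $F = 0$ and $f$ is constant. Then $H = H|_{\VV}$. Thus $\VV$ and $\HH$ are $D$-parallel, and the universal cover splits as in (1). In this case, and also when $k = 2$, we have $dV^{\flat} = i_V H = 0$. Since $V^{\flat}$ has no zeros, $b_1(M) > 0$.

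If $\ker A = 0$, we scale so that $A = \Id$. Then $\brs{V}^2 = 4$ by Theorem \ref{t:structure}(2). So $\zeta, \xi_a$ are orthonormal, and $[\xi_a, \xi_b] = \xi_c$. Let $\nu, \mu^a$ be the dual one-forms, and let $\hat \omega_a$ be the horizontal part of $\omega_a$. By the above, $d\nu$ is horizontal and anti-self-dual, and
\begin{align*}
d\mu^a + \mu^b \wedge \mu^c = -\tfrac12 \hat \omega_a + \eta_a
\end{align*}
with $\eta_a$ anti-self-dual. Since $\hat \omega_a$ is parallel, the horizontal part of $d\hat \omega_a$ is $I_a \hat H = df \wedge \hat \omega_a$. The remaining part is given by the Lie derivatives in (\ref{f:brackets}), so
\begin{align*}
d\hat \omega_a = df \wedge \hat \omega_a + \mu^c \wedge \hat \omega_b - \mu^b \wedge \hat \omega_c.
\end{align*}
Hence $\sigma_a = e^{-f} \hat \omega_a$ satisfies (\ref{f:frame}) with $s = 6e^f$, and $g$ is the metric (\ref{f:metric}). Proposition \ref{p:construction} now gives $Q = \brs{\alpha}^2$.
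\end{proof}
\end{thm}

\section{Solution of the reduced equation} \label{s:Q}

Fix an anti-self-dual frame of any rank, and put $\tilde g = \sum (\mu^a)^2 + \sum (\nu^i)^2 + h$. All integrals in this section are over $M$, with respect to $dV_{\tilde g}$. The flows of $\xi_a, \zeta_i$ generate a group of isometries of $\tilde g$. Its closure $G$ is compact, and the basic functions are the $G$-invariant ones. The leaves are totally geodesic, so on basic objects the divergence and Laplacian of $\tilde g$ agree with those of $h$.

Under (\ref{f:conformal}), $dV_{\tilde g}$ is multiplied by $e^{4u}$ and $\brs{\alpha}^2$ by $e^{-4u}$. The scalar curvature $s_u$ and the $Q$-curvature $Q_u$ of $e^{2u}h$ are given by the local formulas \cite{BO}
\begin{align*}
S_u &:= \tfrac16 e^{2u} s_u = \tfrac16 s - \Delta u - \brs{\N u}^2,\\
q_u &:= e^{4u} Q_u = Q + Pu, \qquad Pu = \Delta^2 u - \divg(\mathcal R \N u), \quad \mathcal R = \tfrac23 s h - 2 \Rc_h.
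\end{align*}
So $\int Q$ and $\int \brs{\alpha}^2$ are conformally invariant, and (\ref{f:main}) becomes the linear equation $Q + Pu = \brs{\alpha}^2$. Extending $\mathcal R$ by zero, we regard the Paneitz operator $P$ as a $G$-invariant elliptic operator on $M$.

The difficulty is to obtain $s_u > 0$. On closed four-manifolds the kernel of $P$ was determined under our hypotheses by Gursky \cite{Gur}, and we use the maximum principle for $s_u$ as in \cite{GM}. We need the result transversally to a foliation, and we argue by duality. The test functions in the next lemma are smoothed logarithms of Green's functions, suggested by the identities of Hang and Yang \cite{HY}.

\begin{lemma} \label{l:test} Suppose $s > 0$, and let $\psi$ be a smooth basic function with $\min \psi = 0$. Then the infimum of $\int \psi q_u$, over smooth basic $u$ with $S_u \geq 0$, is at most zero.
\begin{proof}
Since $\psi$ is smooth and nonnegative, $\brs{\N \psi}^2 \leq C_1 \psi$ for some constant $C_1$. Given $0 < \epsilon < 1$, choose a smooth logarithmic cutoff $\chi : [0,\infty) \to [0,1]$ with $\chi = 1$ on some interval $[0, t_0]$, $\chi = 0$ on $[\epsilon, \infty)$, and $\brs{t \chi'(t)} \leq \epsilon$. Set $\phi = \int_0^{\psi} \chi(t)\, dt$. Then $\phi = \psi$ on $\{\psi \leq t_0\}$, and
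\begin{gather*}
0 \leq \phi \leq \min(\psi, \epsilon), \qquad \brs{\N \phi}^2 \leq C_1 \epsilon,\\
-\Delta \phi = -\chi(\psi) \Delta \psi - \chi'(\psi) \brs{\N \psi}^2 \leq \delta(\epsilon) := \sup_{\{\psi \leq \epsilon\}} \max(-\Delta \psi, 0) + C_1 \epsilon.
\end{gather*}
Since $\Delta \psi \geq 0$ on $\{\psi = 0\}$, we have $\delta(\epsilon) \to 0$ as $\epsilon \to 0$.

Let $w \geq 0$ be a nonzero smooth basic function supported in $\{\psi < t_0\}$. The solution of $(-\Delta + \tfrac16 s) v = w$ is positive and basic. Set $u = \log v$, so that $S_u = w/v \geq 0$. Away from the support of $w$ we have $s_u = 0$, and so $q_u \leq 0$ there by (\ref{f:Q}). Thus $\int (\psi - \phi) q_u \leq 0$.

We have $\Delta u = \tfrac16 s - (S_u + \brs{\N u}^2)$, and so $\int (S_u + \brs{\N u}^2) = \tfrac16 \int s$. Therefore
\begin{align*}
\int \psi q_u \leq \int \phi q_u &= \int \phi Q + \int \Delta \phi \, \Delta u + \int \mathcal R(\N \phi, \N u)\\
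&= \int \phi \left( Q + \tfrac16 \Delta s \right) + \int (-\Delta \phi) \left( S_u + \brs{\N u}^2 \right) + \int \mathcal R(\N \phi, \N u)\\
&\leq C \left( \epsilon + \delta(\epsilon) + \sqrt{\epsilon} \right),
\end{align*}
with $C$ independent of $\epsilon$.
\end{proof}
\end{lemma}

\begin{thm} \label{t:Q} Suppose $s > 0$, and let $\kappa \geq 0$ be a smooth basic function with $\int \kappa = \int Q$. Then $Q + Pu = \kappa$ has a smooth basic solution. It is unique up to a constant, and it satisfies $s_u > 0$.
\begin{proof}
Let $\mathcal K$ be the set of $G$-invariant $u \in W^{1,2}(M)$ of mean zero for which $\Delta u + \brs{\N u}^2 \leq \tfrac16 s$ in the sense of distributions. This set is convex and closed. It is bounded, because $\int \brs{\N u}^2 \leq \tfrac16 \int s$. So $\mathcal K$ is weakly compact, and $\{q_u : u \in \mathcal K\}$ is a weak-$*$ compact convex subset of the dual of the space of smooth basic functions.

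Suppose that $\kappa$ is not in this subset. By the Hahn-Banach theorem there is a smooth basic $\psi$ with
\begin{align*}
\int \psi \kappa < \min_{u \in \mathcal K} \int \psi q_u.
\end{align*}
Since $\int q_u = \int Q = \int \kappa$, we may add a constant to $\psi$ and assume $\min \psi = 0$. Then the left side is nonnegative, and the right side is nonpositive by Lemma \ref{l:test}. This is a contradiction.

So there is $u \in \mathcal K$ for which $Q + Pu = \kappa$ holds against basic test functions. By averaging over $G$ it holds against all test functions. By elliptic regularity $u$ is smooth, and $s_u \geq 0$.

Now let $u$ be any smooth basic solution with $s_u \geq 0$. Since $Q_u \geq 0$, formula (\ref{f:Q}) gives $\Delta_u s_u \leq \tfrac14 s_u^2$, where $\Delta_u$ is the Laplacian of the changed frame. Also $s_u \not\equiv 0$, because $\int e^u S_u = \tfrac16 \int s e^u > 0$. By the strong maximum principle $s_u > 0$.

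Finally, let $\phi$ be basic with $P\phi = 0$. Every $u + t\phi$ is a solution. The set of $t \in \mathbb R$ with $s_{u + t\phi} > 0$ is open and nonempty, and it is closed by the previous paragraph. So $\int \brs{\N(u + t\phi)}^2 \leq \tfrac16 \int s$ for all $t$, and $\phi$ is constant.
\end{proof}
\end{thm}

\begin{thm} \label{t:CY} Call an anti-self-dual frame \emph{admissible} if it is conformal to a frame with $s > 0$ and satisfies $\int Q = \int \brs{\alpha}^2$.
\begin{enumerate}
\item A frame is conformal to one with $s > 0$ and $Q = \brs{\alpha}^2$ if and only if it is admissible. The conformal factor is unique up to scale.
\item A compact hypercomplex eight-manifold with $b_1 = 0$ has a strong HKT metric with $H \neq 0$ if and only if its hypercomplex structure is that of an admissible frame of rank one. This metric is then its only strong HKT metric, up to scale.
\end{enumerate}
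\begin{proof}
The two conditions are conformally invariant, so they are necessary in (1). The rest of (1) is Theorem \ref{t:Q} with $\kappa = \brs{\alpha}^2$. The existence statement in (2) follows from (1), Proposition \ref{p:construction} and Theorem \ref{t:eight}.

For uniqueness, let $g$ be such a metric, scaled so that $\Ob V = -\Id$, and let $g'$ be another strong HKT metric. If $g'$ were hyperK\"ahler, its Levi-Civita connection would be $\Ob$, and $\divg_{g'} V = -8$, which is impossible. So by Theorem \ref{t:eight} we may scale $g'$ so that its canonical field satisfies $\Ob V' = -\Id$. Then $Y = V - V'$ is Obata parallel, and $[V, Y] = Y$. As $V$ is Killing for $g$, the operator $L_V$ is skew on $L^2$, so $Y = 0$.

The two frames thus have the same vertical fields and the same complex structures on $TM / \VV$. Hence $\sigma'_a = e^{2u} \sigma_a$ with $u$ basic. Since $\sigma$ determines $\mu$, and $\nu = -I\mu^1$, the frames are related by (\ref{f:conformal}). By (1), $u$ is constant. The metric (\ref{f:metric}) is unchanged by constant $u$, so $g' = g$.
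\end{proof}
\end{thm}

\section{Compact examples} \label{s:examples}

We first recall the hyperbolic ansatz of \cite{LeB}, in the orbifold form of \cite{AL} \S 5. Fix integers $\ell, p \geq 1$ and $\ell$ distinct points of hyperbolic space $(\mathbb H^3, g_{\mathbb H})$. Let $\rho_j$ be the distance to the $j$-th point, and let $\rho$ be the distance to a base point. Set
\begin{align*}
U = p + \sum_{j=1}^{\ell} \frac{1}{e^{2\rho_j} - 1}, \qquad h_0 = U g_{\mathbb H} + U^{-1} \vartheta^2,
\end{align*}
where $\vartheta$ is a circle connection with $d\vartheta = \star dU$. Then $\sech^2\! \rho \, h_0$ extends to an anti-self-dual orbifold metric on $\hat M = \#_{\ell} \overline{\mathbb{CP}}{}^2$. It has cone angle $2\pi/p$ along a two-sphere $\Sigma$ with $\Sigma \cdot \Sigma = -\ell$, and is smooth on the simply connected complement of $\Sigma$. By the Gauss-Bonnet and signature formulas of \cite{AL},
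\begin{align*}
\chi_{\mathrm{orb}} = \ell + 2 - 2(1 - p^{-1}), \qquad \tau_{\mathrm{orb}} = -\ell + \tfrac13 (1 - p^{-2}) \ell.
\end{align*}
Since $W^+ = 0$, we obtain
\begin{align} \label{f:total}
\int_{\hat M} Q \, dV = 4\pi^2 (2\chi_{\mathrm{orb}} + 3\tau_{\mathrm{orb}}) = 4\pi^2 \, \frac{4p - \ell}{p^2}, \qquad \chi_{\mathrm{orb}} = \ell + \frac{2}{p} > 0.
\end{align}

The metric $h_0$ is conformal to LeBrun's scalar-flat K\"ahler metric $z^2 h_0$, where $z$ is the height in the upper half-space model. On circle-invariant functions the Laplacian of $h_0$ is $U^{-1} \Delta_{\mathbb H}$. Since $\Delta_{\mathbb H} z = -z$, the scalar curvature of $h_0$ is $-6/U$. Since $\Delta_{\mathbb H} \sech \rho = -\sech \rho - 2 \sech^3 \rho$, that of $\sech^2\! \rho \, h_0$ is $12/U$. So the conformal Laplacian is positive, and the conformal class contains a metric with $s > 0$.

\begin{prop} \label{p:frames} Suppose that either $r = 0$ and $\ell = 4p$, or $1 \leq r \leq \ell < 4p$. Then there is a compact simply connected manifold $M^{7+r}$ with $b_2 = \ell - r$ which carries a frame of rank $r$, with leaf space $\hat M$, such that $s > 0$ and $Q = \brs{\alpha}^2$.
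\begin{proof}
The isotropy group $\mathbb Z_p$ acts on $\mathbb C^2$ through one factor, and so acts faithfully on $\Lambda^+$. The oriented frame bundle of $\Lambda^+$ is therefore a smooth seven-manifold. As $\hat M \setminus \Sigma$ is simply connected, its fundamental group is a quotient of $\pi_1(SO(3))$. So its universal cover $N$ is compact, and carries a frame of rank zero with leaf space $\hat M$. The leaves are rational homology spheres, so $H^2(N; \mathbb R) \cong H^2(\hat M; \mathbb R)$ and $H^2(N; \mathbb Z) \cong \mathbb Z^{\ell}$. Since $b^+(\hat M) = 0$, every real class is represented by the pullback of an anti-self-dual harmonic form.

If $r = 0$, take $M = N$, which is admissible by (\ref{f:total}). If $r \geq 1$, let $M \to N$ be the principal $T^r$-bundle whose Chern classes are $r$ members of a basis of $H^2(N; \mathbb Z)$. Then $M$ is simply connected and $b_2(M) = \ell - r$. Choose connection forms whose curvatures are the anti-self-dual representatives, and let $\nu^i$ be these forms multiplied by a constant $t$. By (\ref{f:total}) we have $\int Q > 0$, so we can choose $t > 0$ with $\int \brs{\alpha}^2 = \int Q$. In both cases Theorem \ref{t:CY}(1) applies.
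\end{proof}
\end{prop}

\begin{thm} \label{t:examples} The following compact simply connected manifolds exist, and none of them is a Riemannian product.
\begin{enumerate}
\item For every $n \geq 2$ and $b \geq 0$, a strong HKT manifold of dimension $4n$ with $b_2 = b$. Its Bismut holonomy is exactly $Sp(1)$ if $(n,b) \neq (2,0)$.
\item For every $b \geq 1$, a strong torsion $\Spin(7)$ manifold with $b_2 = b$ and Bismut holonomy $SU(2)$.
\item For every $p \geq 1$, a strong torsion $G_2$ manifold with $b_2 = 4p$, Bismut holonomy $SU(2)$, $V = 0$ and $\tau_0 \neq 0$.
\end{enumerate}
\begin{proof}
For (1), apply Propositions \ref{p:frames} and \ref{p:construction} with $r = 4n - 7$, $\ell = r + b$ and $4p > \ell$. Item (2) is the case $n = 2$, because $Sp(2) \subset \Spin(7)$.

For (3), take $r = 0$ and $\ell = 4p$, and apply Proposition \ref{p:construction} to $M \times S^1$ with $\nu^1 = dt$. The metric is a product, and $H$ is a closed form pulled back from $M$. The forms $\mu^a$ and $s\sigma_a$ are parallel, and hence so is the $SU(2)$-invariant $G_2$ structure
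\begin{align*}
\varphi = \mu^{123} - \tfrac{s}{6} \sum \mu^a \wedge \sigma_a.
\end{align*}

We next compute the holonomy when $\ell \geq 2$. In all cases it is a connected subgroup of $Sp(1)$ acting on $\HH$, so we must exclude the trivial group and $U(1)$. If it is trivial, then $M$ is a compact simply connected Lie group. So $b_2(M) = 0$ and $\ell = r$. This group is semisimple of rank at least $r + 1$, so $7 + r \geq 3(r+1)$. As $r = 0$ or $r \equiv 1 \bmod 4$, this forces $\ell \leq 1$, a contradiction.

If the holonomy is $U(1)$, the parallel anti-self-dual horizontal forms make up a line, spanned by a form $\tau$ with $\brs{\tau}_g^2 = 2$. The fields $\xi_a, \zeta_i$ preserve this line and the length, so $\tau$ is basic. It defines a $\hat \N$-parallel almost complex structure on $\hat M$ which induces the opposite orientation. This structure is integrable, since a three-form in dimension four has no $(3,0)$ part. As $\hat H = -\star_{\hat g} df$ and the orientation is reversed, its Lee form is $-df$. So $e^f \hat g$ is K\"ahler. In the complex orientation $b^+ = \ell \geq 2$, so there is a nonzero holomorphic two-form. Hence the total scalar curvature of $e^f \hat g$ is nonpositive. This contradicts the positivity of the conformal Laplacian.

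In case (3), the canonical vector field of $\varphi$ is parallel (\cite{KS} Theorem 7.4), so it is a constant combination of the $\xi_a$. It is also $SU(2)$-invariant, so it vanishes. Then $\tau_0 \neq 0$ by \cite{KS} Proposition 7.5, since $H \neq 0$.

Finally, suppose that $M = M' \times M''$ is a Riemannian product. We use that $\hat M$ has no line field, because $\chi_{\mathrm{orb}} \neq 0$. Let $\mathfrak v$ be the Lie algebra spanned by $\xi_a, \zeta_i$. Each $\xi \in \mathfrak v$ is a sum $\xi' + \xi''$ of Killing fields on the factors. Inner products in $\mathfrak v$ are constant, so by separation of variables the same is true in $\mathfrak v' + \mathfrak v''$. The orthogonal complement of $\mathfrak v$ in $\mathfrak v' + \mathfrak v''$ consists of horizontal fields, and is a sum of $\mathfrak v$-modules of dimension one or three. Any such summand gives a line field on $\hat M$. Hence $\mathfrak v = \mathfrak v' \oplus \mathfrak v''$, and we may assume $\mathfrak{su}(2) \subset \mathfrak v'$.

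The invariant bundle $\HH \cap TM''$ then lies in the kernel of every $F^a$. The self-dual parts of the $F^a$ are independent, so this bundle has rank at most one. It cannot have rank one, so it is zero. Thus $TM''$ is spanned by the abelian algebra $\mathfrak v''$. So $M''$ is a simply connected torus, that is, a point.
\end{proof}
\end{thm}

\begin{ex} \label{ex:explicit}
For $\ell = r = 1$ the solution is explicit. Put $x = e^{-2\rho_1} \in [0,1]$ and $y = p - (p-1)x$, so that $U = y/(1-x)$. Take
\begin{align*}
h = x h_0 = \frac{y}{4x(1-x)} dx^2 + \frac{(1-x)y}{4} g_{S^2} + \frac{x(1-x)}{y} \vartheta^2, \qquad \alpha = \sqrt{4p-1} \, d(U^{-1} \vartheta).
\end{align*}
For this metric, and for functions $\phi$ of $x$, one computes
\begin{align*}
s = \frac{24}{y}, \qquad \brs{E}^2 = \frac{16 (p-1)^2 (1-x)^2}{y^4}, \qquad \Delta \phi = \frac{4 \left( x(1-x)^2 \phi' \right)'}{(1-x)y}.
\end{align*}
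Substituting in (\ref{f:Q}) gives $Q = 8(4p-1) y^{-4} = \brs{\alpha}^2$, and integrating recovers (\ref{f:total}). For $p = 1$, $h$ is the Fubini-Study metric and $M = SU(3)$. For $p \geq 2$ we obtain a compact simply connected strong HKT eight-manifold with $b_2 = 0$ whose potential $f = -\log y$ is not constant. In particular its Bismut connection is not flat.
\end{ex}

\begin{rmk} \label{r:conflict}
It is stated in \cite{BFGV} that $f$ is constant on every compact simply connected strong HKT eight-manifold. Example \ref{ex:explicit} shows that this is not the case.

In \cite{Pap} Theorem 1.2, the only nonproduct example with a free $U(2)$-action and simply connected quotient is $SU(3)$. The proof uses the relation $3c_1^2 + 2\chi + 3\tau = 0$. This is the condition $\int Q = \int \brs{\alpha}^2$ for one particular value of the constant $t$ in Proposition \ref{p:frames}, but $t$ is free. Take $p = 1$ and $\ell \in \{2,3\}$, and let $M$ be the unitary frame bundle of the positive spinors of a $\Spin^c$ structure with primitive $c_1$. The construction then gives a simply connected strong HKT manifold with a free $U(2)$-action and $b_2 = \ell - 1$.
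\end{rmk}

\end{document}
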